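\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\En}{\mathcal E}
\newcommand{\Df}{\mathcal D}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Nodal length, curvature and Yau's lower bound]{Nodal length, curvature and the optimal form of Yau's lower bound on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact formula for the nodal length of a Laplace eigenfunction on a closed surface $M$. It writes the length as $\frac1\pi\sqrt\lambda\,\mathrm{Area}(M)$, plus a curvature term of size $O(\lambda^{-1/2})$, plus nonnegative terms that measure the bending and the crossing of level lines. Hence the optimal constant in the Br\"uning--Yau lower bound is $1/\pi$, and we show that the same constant holds in every open set. In nonnegative curvature the bound has no error term, and only plane waves attain it. For curvature at least $-k^2$ we find the best possible bound at every eigenvalue. As an application, the shortest nodal set of a spherical harmonic of degree $\ell$ has length $4\ell+2+o(1)$.
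\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected smooth surface with Gauss curvature $K$. Let $\varphi$ be a real eigenfunction, $-\Delta\varphi=\lambda\varphi$ with $\lambda>0$, and let $N=\{\varphi=0\}$ be its nodal set. The components of $M\setminus N$ are the nodal domains. We write $|\cdot|$ for the area of a region and for the length of a curve, and put $K^\pm=\max(\pm K,0)$.

Georgiev and Mukherjee \cite{GM} used Brownian motion to show that nodal domains cannot be too thin. For inner radius bounds, see \cite{Ma} on surfaces and \cite{CM,Ch} in higher dimensions. It is observed in \cite{GM} that on a surface a nodal domain tends to resemble a tube around a tree. The mean width of these tubes is $|M|/|N|$, and we ask how large it can be. This is the question of lower bounds on nodal length, for which Steinerberger \cite{St} introduced the heat flow method.

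Yau's conjecture \cite{Y} predicts that $|N|$ is comparable to $\sqrt\lambda$. On surfaces the lower bound is due to Br\"uning \cite{Br} and Yau, and the upper bound for smooth metrics was obtained recently in \cite{O}. In higher dimensions the lower bound is due to Donnelly and Fefferman \cite{DF} for analytic metrics and to Logunov \cite{Lo} in general.

These results leave open how short a nodal set can actually be. Br\"uning and Gromes \cite{BG} proved for planar domains that $|N|/(\sqrt\lambda\,|M|)$ is asymptotically at least $1/(2j_0)\approx0.208$, where $j_0$ is the first zero of the Bessel function $J_0$. Savo \cite{Sa} obtained the constant $1/11$ on closed surfaces, when $K\ge0$ or $\lambda$ is large. For a plane wave on a flat torus the ratio is $1/\pi\approx0.318$. Our first result says that this is the extremal case. Throughout,
\[
\gamma=\frac{\pi^2-4}{8}.
\]

\begin{theorem}\label{sharp}
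Every eigenfunction on a closed surface satisfies
\begin{equation}\label{eq:sharp}
|N|\ \ge\ \frac{\sqrt\lambda}{\pi}\,|M|-\frac{\gamma}{\pi\sqrt\lambda}\int_MK^-.
\end{equation}
Equality holds if and only if $M$ is flat and the lift of $\varphi$ to $\RR^2$ is a plane wave $c\cos(\sqrt\lambda\,x\cdot e+c')$, $|e|=1$.
\end{theorem}

In particular $|N|\ge\sqrt\lambda\,|M|/\pi$ whenever $K\ge0$. No bound on the injectivity radius or on the growth of $\varphi$ is involved. The inequality comes from an identity, which requires the following notions.

\begin{definition}[Phase and bending energy]\label{def}
On the set $\{\varphi\ne0,\ \nabla\varphi\neq0\}$, which has full measure, let
\[
\nu=\frac{\nabla|\varphi|}{|\nabla\varphi|},\qquad
\psi=\arctan\frac{|\nabla\varphi|}{\sqrt\lambda\,|\varphi|}\in\Big(0,\frac\pi2\Big).
\]
Put
\[
\Gamma(\psi)=\tfrac12(\psi^2-\sin^2\psi),\qquad
W(\psi)=(\psi-\sin\psi\cos\psi)\sin\psi\cos\psi .
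\]
The bending energy of $\varphi$ in a set $U$ is $\En(U)=\int_UW(\psi)\,|\nabla\nu|^2$. The number of crossings is $s(\varphi)=\sum_x(n_x-1)$, where $x$ runs over the zeros of $\varphi$ and $n_x$ is the order of vanishing at $x$.
\end{definition}

Note that $0<\Gamma<\gamma=\Gamma(\pi/2)$ and $0<W<1$ on $(0,\pi/2)$.

\begin{theorem}\label{formula}
Every eigenfunction on a closed surface satisfies
\begin{equation}\label{eq:formula}
\pi\sqrt\lambda\,|N|=\lambda|M|+\En(M)+2\pi\gamma\,s(\varphi)+\int_M\Gamma(\psi)K .
\end{equation}
\end{theorem}

On the unit sphere, a spherical harmonic of degree $\ell$ has nodal length at most $2\pi\ell$, and this is sharp. The known lower bounds are not; see Gichev \cite{Gi}. Formula \eqref{eq:formula} determines the minimum up to an error that tends to zero.

\begin{corollary}\label{sphere}
Every spherical harmonic of degree $\ell\ge2$ on $\mathbb S^2$ has $|N|\ge4\sqrt{\ell(\ell+1)}$, and the zonal harmonic exceeds this bound by $O(\ell^{-1}\log\ell)$. Thus the least nodal length in degree $\ell$ is $4\ell+2+O(\ell^{-1}\log\ell)$.
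\end{corollary}

The formula also shows what a nearly extremal eigenfunction must look like. Let $M_\pm=\{\pm\varphi>0\}$, let $\chi$ denote the Euler characteristic, and let
\[
\Df=\pi\sqrt\lambda\,|N|-\lambda|M|+\gamma\int_MK^-\ \geq 0
\]
be the deficit in \eqref{eq:sharp}.

\begin{theorem}\label{stability}
There is an absolute constant $C$ such that
\[
s(\varphi)+\sum_\Omega|\chi(\Omega)|+\lambda\,\big||M_+|-|M_-|\big|
\le C\Big(\sqrt{\lambda|M|\Df}+\Df+\int_M|K|\Big),
\]
where $\Omega$ runs over the nodal domains.
\end{theorem}

So if $|N|/\sqrt\lambda\to|M|/\pi$ along a sequence with $\lambda\to\infty$, then these eigenfunctions have $o(\lambda)$ crossings and $o(\lambda)$ simply connected nodal domains, and each sign occupies asymptotically half of the surface.

In negative curvature \eqref{eq:sharp} is empty for small $\lambda$. Our next result gives the optimal bound at every eigenvalue. For $k\ge0$ and $\lambda>0$, let $y$ be a nonzero solution of
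\begin{equation}\label{eq:model}
y''+k\tanh(kt)\,y'+\lambda y=0,\qquad y(0)=0 .
\end{equation}
Let $d$ be the first positive zero of $y'$, and put $\rho(\lambda,k)=\int_0^d\cosh(kt)\,dt$. For example, $\rho(\lambda,0)=\pi/(2\sqrt\lambda)$.

\begin{theorem}\label{comparison}
If $K\ge-k^2$, then every eigenfunction satisfies
\[
\frac{|N|}{|M|}\ge\frac1{2\rho(\lambda,k)} .
\]
For all $k\ge0$ and $\lambda>0$, the right hand side is the infimum of $|N|/|M|$ over all closed surfaces with $K\ge-k^2$ and all their eigenfunctions with eigenvalue $\lambda$.
\end{theorem}

This applies to all closed hyperbolic surfaces, uniformly in the genus and including small eigenvalues. It can be viewed as a sharp analogue of Buser's inequality \cite{Bu} for nodal sets.

Finally, the bound is local and needs no boundary conditions.

\begin{theorem}\label{local}
Let $D$ be a compact topological disc with smooth boundary in a Riemannian surface. Let $\varphi\not\equiv0$ solve $-\Delta\varphi=\lambda\varphi$, $\lambda>0$, in the interior of $D$, and let $N$ be its zero set there. Then
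\[
|N|+\frac12|\pa D|\ \ge\ \frac{\sqrt\lambda}{\pi}\,|D|-\frac{\gamma}{\pi\sqrt\lambda}\int_DK^+ .
\]
\end{theorem}

As a consequence, Sturm's count of zeros survives in two dimensions as a lower bound, with the one-dimensional constant.

\begin{corollary}\label{sturm}
Let $U$ be a connected Riemannian surface, not necessarily complete, and let $V\in C^\infty(U)$ be real. If $u_\hbar\not\equiv0$ are real solutions of $\hbar^2\Delta u_\hbar+Vu_\hbar=0$, then
\[
\liminf_{\hbar\to0}\ \hbar\,|\{u_\hbar=0\}|\ \ge\ \frac1\pi\int_U\sqrt{V^+}.
\]
\end{corollary}

With $V=1$, this shows that every weak limit of the normalized nodal measures $\lambda^{-1/2}\mathcal H^1|_N$ dominates $1/\pi$ times the area measure.

We add some remarks on related work. Writing the nodal volume as the integral of a divergence is an idea of Dong \cite{Do}; see also Sogge and Zelditch \cite{SZ}. Formulas of this kind for general functions appear in \cite{AP,Ju}. The new point here is that such a vector field can be combined with the Gauss--Bonnet field of the level lines so that the remainder becomes a square.

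For a single planar domain our identity contains P\'olya's inequality $\sqrt{\lambda_1(\Omega)}\,|\Omega|\le\frac\pi2|\pa\Omega|$ \cite{Po}. That inequality holds for simply and doubly connected domains and is classically proved with parallel curves; compare \cite{PW}. It fails for domains with many holes, and nodal domains can have many holes.

All our results are two-dimensional. We do not determine the optimal constant in higher dimensions (see Remark \ref{higher}), nor whether zonal harmonics are exact minimizers.

\subsection{Basic heuristics}
Brownian motion conditioned to stay in a nodal domain has a drift proportional to $\nabla\log|\varphi|$. The field $\nu$ is the direction of this drift, and $\psi$ encodes its size. In one dimension $\psi$ is the Pr\"ufer angle. It falls from $\pi/2$ to $0$ at the constant speed $\sqrt\lambda$ as one moves from a zero to an extremum, so zeros are $\pi/\sqrt\lambda$ apart.

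On a surface, the divergence of $\sqrt\lambda\,\psi\,\nu$ equals $-\lambda$ plus a term linear in the curvature of the level lines, and this term has no sign. We cancel it with a second vector field, whose flux through the nodal set is a multiple of the geodesic curvature. The two sides of a nodal line see opposite curvatures, so this flux disappears in the sum over all nodal domains. What is left is quadratic in the curvature and has a sign.

In geometric terms, a nodal domain with holes may be wider on average than a strip. But each hole gains at most $2\pi\gamma/\lambda$ in area, each simply connected domain loses at least as much, and Euler's formula balances the two.

\subsection{Outline of the paper}
Section \ref{prelim} collects the local structure of nodal sets and proves a general flux formula. In Section \ref{length} we prove Theorems \ref{sharp}, \ref{formula} and \ref{stability} and Corollary \ref{sphere}. In Section \ref{curv} we adapt the vector field to the model \eqref{eq:model} and prove Theorem \ref{comparison}. Section \ref{loc} contains the proofs of Theorem \ref{local} and Corollary \ref{sturm}.

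\section{Preliminaries: nodal sets, level lines and fluxes}\label{prelim}

\subsection{Local structure of the nodal set}\label{structure}
By unique continuation \cite{Ar}, $\varphi$ vanishes to a finite order $n=n_x$ at each zero $x$. Its leading Taylor term in normal coordinates is a nonzero harmonic polynomial $P$ of degree $n$ (see \cite{Be,Che}). In geodesic polar coordinates $(r,\vartheta)$, the function $r^{-n}\varphi$ is therefore smooth up to $r=0$, where it equals $c\cos n(\vartheta-\vartheta_0)$ with $c\neq 0$. Near $x$ we have
\begin{equation}\label{eq:bers}
|\varphi|\le Cr^n,\qquad |\nabla\varphi|\ge C^{-1}r^{n-1},\qquad|\nabla^2\varphi|\le Cr^{n-2}.
\end{equation}
By the implicit function theorem, $N$ consists near $x$ of $2n$ arcs, smooth up to $x$ and separated by angles $\pi/n$. We call $x$ singular if $n\ge2$. Singular points are isolated.

On a closed surface, $N$ is thus a finite graph, possibly with smooth closed components, and $\chi(N)=-s(\varphi)$. Each nodal domain is the interior of a compact surface with corners, and each nodal arc bounds two nodal domains of opposite signs. Hence
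\begin{equation}\label{eq:euler}
\sum_\Omega|\pa\Omega|=2|N|,\qquad\sum_\Omega\chi(\Omega)=\chi(M)+s(\varphi).
\end{equation}
The critical points with $\varphi\ne0$ form a null set. Indeed, $\nabla^2\varphi=0$ almost everywhere on $\{\nabla\varphi=0\}$, whereas $\Delta\varphi\ne0$ at such points.

\subsection{The geometry of level lines}
Where $\varphi\ne0$ and $\nabla\varphi\ne0$, put $v=\log|\varphi|$ and $p=|\nabla v|$, so that $\nabla v=p\nu$. Define
\[
H=\dv\nu,\qquad B=\nabla_\nu\nu,\qquad J=H\nu-B .
\]
Up to sign, $H$ is the curvature of the level lines, and $B\perp\nu$ is the curvature vector of the gradient lines. If $\tau\perp\nu$ is a unit vector, then $\nabla_\tau\nu=H\tau$. Hence $|\nabla\nu|^2=H^2+|B|^2=|J|^2$.

\begin{lemma}\label{pointwise}
We have
\begin{gather}
\nabla p=-(\lambda+p^2+pH)\,\nu+pB,\label{eq:dp}\\
p^2J=\Delta v\,\nabla v-\nabla_{\nabla v}\nabla v,\label{eq:J}\\
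\dv J=-K.\label{eq:divJ}
\end{gather}
\end{lemma}

\begin{proof}
The eigenvalue equation gives $\pa_\nu p+pH=\Delta v=-\lambda-p^2$. By symmetry of the Hessian, $\nabla p=\nabla_\nu\nabla v=(\pa_\nu p)\nu+pB$. These two relations give \eqref{eq:dp} and \eqref{eq:J}.

The Ricci identity reads $\dv(\nabla_\nu\nu)=\pa_\nu H+\operatorname{tr}\big((\nabla\nu)^2\big)+K$. The endomorphism $\nabla\nu$ has eigenvalues $0$ and $H$, so the trace is $H^2$. Since $\dv(H\nu)=\pa_\nu H+H^2$, we get \eqref{eq:divJ}.
\end{proof}

\subsection{A flux formula}
Call a pair of functions $(\alpha,\beta)$ of $p$ \emph{admissible} if both are smooth on $[0,\infty)$, both are smooth functions of $1/p$ up to $p=\infty$, and $\alpha(0)=\beta(0)=\beta'(0)=0$.

\begin{lemma}\label{flux}
Let $(\alpha,\beta)$ be admissible and $X=\alpha(p)\nu+\beta(p)J$. For every nodal domain $\Omega$, the function $\dv X$ is integrable on $\Omega$, and
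\begin{equation}\label{eq:flux}
-\int_\Omega\dv X=\alpha(\infty)\,|\pa\Omega|-\beta(\infty)\Big(2\pi\chi(\Omega)-\int_\Omega K\Big).
\end{equation}
Consequently,
\begin{equation}\label{eq:fluxM}
-\int_M\dv X=2\alpha(\infty)\,|N|-2\pi\beta(\infty)\,s(\varphi).
\end{equation}
Formula \eqref{eq:flux} also holds when $\Omega$ is the interior of a compact connected surface with smooth nonempty boundary, and $\varphi$ is its first Dirichlet eigenfunction.
\end{lemma}

\begin{proof}
By \eqref{eq:J},
\[
X=\frac{\alpha(p)}p\,\nabla v+\frac{\beta(p)}{p^2}\big(\Delta v\,\nabla v-\nabla_{\nabla v}\nabla v\big).
\]
Both quotients are smooth in $p\geq 0$, and $p=|\nabla v|$ is locally Lipschitz in $\Omega$. So $X$ is locally Lipschitz in $\Omega$, including at the critical points.

Near a nonsingular point of $\pa\Omega$, both $\nu$ and $1/p=|\varphi|/|\nabla\varphi|$ are smooth up to the boundary, and hence so is $X$. On $\pa\Omega$ the field $\nu$ is the inner normal and $H=-k_g$, where $k_g$ is the geodesic curvature, positive for convex domains. The inward flux density there is
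\[
X\cdot\nu=\alpha(\infty)-\beta(\infty)k_g .
\]

Now let $x\in\pa\Omega$ be a singular point of order $n$. By \eqref{eq:bers}, $p\ge c/r$ and $|\nabla\nu|\le C/r$ near $x$. Since $\alpha',\beta'=O(p^{-2})$ at infinity, Lemma \ref{pointwise} gives
\[
|\dv X|\le C\big(1+|\nabla\nu|+p^{-1}|\nabla\nu|^2\big)\le C/r,
\]
which is integrable.

In the Euclidean plane, if $\nu=\pm(\cos\theta,\sin\theta)$, then $J=(\pa_2\theta,-\pa_1\theta)$. For the polynomial $P$ we have $\theta=(1-n)\vartheta+\mathrm{const}$, so $J=(1-n)r^{-1}\pa_r$. The rescalings $\varepsilon^{-n}\varphi(\exp_x\varepsilon\,\cdot)$ converge smoothly to $P$, and $p\to\infty$ uniformly as $r\to0$. Therefore $r\,X\cdot\pa_r\to\beta(\infty)(1-n)$ uniformly. The inward flux through the arc $\{r=\varepsilon\}$ in one corner of $\Omega$ thus tends to $-\beta(\infty)(\pi-\pi/n)$. Note that $\pi-\pi/n$ is the exterior angle of that corner.

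We apply the divergence theorem to $\Omega$ with the $\varepsilon$-discs about the singular points removed, and let $\varepsilon\to0$. This gives
\[
-\int_\Omega\dv X=\alpha(\infty)|\pa\Omega|-\beta(\infty)\Big(\int_{\pa\Omega}k_g+\sum\text{exterior angles}\Big).
\]
The Gauss--Bonnet theorem turns this into \eqref{eq:flux}. Summing over the nodal domains, and using \eqref{eq:euler} and $\int_MK=2\pi\chi(M)$, we obtain \eqref{eq:fluxM}.

A first Dirichlet eigenfunction is smooth up to the boundary, and its gradient does not vanish there by Hopf's lemma. So the same proof applies, with no corners.
\end{proof}

\section{The length formula and its consequences}\label{length}

Since $p=\sqrt\lambda\tan\psi$, equation \eqref{eq:dp} can be written as
\begin{equation}\label{eq:dpsi}
\nabla\psi=-\big(\sqrt\lambda+H\sin\psi\cos\psi\big)\nu+\sin\psi\cos\psi\,B .
\end{equation}
Together with \eqref{eq:divJ}, this gives, for every smooth function $F$,
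\begin{equation}\label{eq:FJ}
\dv\big(F(\psi)J\big)=-F'(\psi)\Big(\sqrt\lambda\,H+\sin\psi\cos\psi\,|\nabla\nu|^2\Big)-F(\psi)K .
\end{equation}
It also gives
\[
\dv\big(\sqrt\lambda\,\psi\,\nu\big)=-\lambda+\sqrt\lambda\,H\,(\psi-\sin\psi\cos\psi).
\]
The function $\Gamma$ satisfies $\Gamma'=\psi-\sin\psi\cos\psi$. Hence the terms linear in $H$ cancel for the field $X=\sqrt\lambda\,\psi\,\nu+\Gamma(\psi)J$, and
\begin{equation}\label{eq:key}
\dv X=-\lambda-W(\psi)\,|\nabla\nu|^2-\Gamma(\psi)K .
\end{equation}
The pair $(\alpha,\beta)=(\sqrt\lambda\,\psi,\Gamma(\psi))$ is admissible, with $\alpha(\infty)=\frac\pi2\sqrt\lambda$ and $\beta(\infty)=\gamma$. Inserting \eqref{eq:key} into \eqref{eq:flux}, we obtain the following.

\begin{proposition}\label{domain}
In both settings of Lemma \ref{flux},
\begin{equation}\label{eq:domain}
\frac\pi2\sqrt\lambda\,|\pa\Omega|=\lambda|\Omega|+\En(\Omega)+2\pi\gamma\,\chi(\Omega)-\int_\Omega\big(\gamma-\Gamma(\psi)\big)K .
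\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{formula}]
Insert \eqref{eq:key} into \eqref{eq:fluxM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Since $\Gamma K\ge-\gamma K^-$, formula \eqref{eq:formula} gives
\begin{equation}\label{eq:deficit}
\Df\ge\En(M)+2\pi\gamma\,s(\varphi)\ge0,
\end{equation}
which proves \eqref{eq:sharp}.

Suppose $\Df=0$. Then $\nabla\nu=0$ on the open dense set where $\nu$ is defined. There $J=0$, so $K=0$ by \eqref{eq:divJ}, and $M$ is flat. On a small open set, $\varphi$ depends on a single Euclidean coordinate. Its lift to $\RR^2$ is real analytic, and is therefore a plane wave.

Conversely, for a plane wave on a flat surface the last three terms of \eqref{eq:formula} vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
Here $\lambda=\ell(\ell+1)$, $|M|=4\pi$ and $K=1$, so the lower bound is Theorem \ref{sharp}.

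Let $\varphi=P_\ell(\cos\theta)$ be the zonal harmonic. Then $s(\varphi)=0$ and $|\nabla\nu|^2=\cot^2\theta$. Since $W<1$, the band $1/\ell\le\theta\le\pi-1/\ell$ contributes $O(\log\ell)$ to $\En$.

As a function of $\theta$, $\varphi$ is an even trigonometric polynomial of degree $\ell$, with $|\varphi|\le\varphi(0)=1$. Bernstein's inequality gives $|\varphi''|\le\ell^2$. For $\theta\le1/\ell$ it follows that $\varphi\ge1/2$ and $|\varphi'|\le\ell^2\theta$, so $\psi\le2\ell\theta$. As $W\le\psi^2$, this cap contributes $O(1)$ to $\En$, and so does the opposite one.

By \eqref{eq:formula}, $\pi\sqrt\lambda\,|N|=4\pi\lambda+O(\log\ell)$. Finally, $4\sqrt\lambda=4\ell+2+O(1/\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
The bound on $s(\varphi)$ is contained in \eqref{eq:deficit}.

Let $F(\psi)=\int_0^\psi W$, so that $0\le F\le F(\pi/2)=\pi/16$. The pair $(0,F(\psi))$ is admissible. By \eqref{eq:flux} and \eqref{eq:FJ},
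\[
\frac{\pi^2}8\,\chi(\Omega)=\int_\Omega\Big(\frac\pi{16}-F\Big)K-\int_\Omega W\Big(\sqrt\lambda\,H+\sin\psi\cos\psi\,|\nabla\nu|^2\Big).
\]
We take absolute values and sum over the nodal domains. Since $|H|\le|\nabla\nu|$ and $W<1$, the Cauchy--Schwarz inequality gives
\[
\frac{\pi^2}8\sum_\Omega|\chi(\Omega)|\le\int_M|K|+\sqrt{\lambda|M|\,\En(M)}+\En(M).
\]

Next, sum \eqref{eq:domain} over the positive and over the negative nodal domains separately. In both cases the left hand side is $\frac\pi2\sqrt\lambda\,|N|$. Subtracting,
\[
\lambda\big||M_+|-|M_-|\big|\le\En(M)+2\pi\gamma\sum_\Omega|\chi(\Omega)|+\gamma\int_M|K| .
\]
Since $\En(M)\le\Df$, the theorem follows.
\end{proof}

\begin{remark}\label{higher}
In higher dimensions the same vector field satisfies
\[
\dv X=-\lambda-W\,(H^2+|B|^2)-\Gamma\,\big(|\mathrm{II}|^2-H^2+\mathrm{Ric}(\nu,\nu)\big),
\]
where $\mathrm{II}$ is the second fundamental form of the level set. The expression $|\mathrm{II}|^2-H^2$ vanishes on surfaces, but has no sign in general. This reflects the thin spikes discussed in \cite{GM}, which can raise the first eigenvalue of a domain while adding almost no boundary area. We do not know whether $1/\pi$ remains the optimal constant in dimension three or more.
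\end{remark}

\section{The optimal bound under a lower curvature bound}\label{curv}

The field of Section \ref{length} has no quadratic remainder on a plane wave. We now construct one with no quadratic remainder on the solution of \eqref{eq:model}.

Put $f(t)=\cosh kt$ and $h=f'/f$, so that $h'=k^2-h^2$ and $(fy')'=-\lambda fy$. We may assume $y'(0)>0$. The number $d$ is finite. Otherwise $y$ would be positive and increasing, and then $fy'\to-\infty$, a contradiction. We normalize $y$ by $\lambda y(d)^2=1$.

The function $p(t)=y'/y$ satisfies
\[
p'=-Q,\qquad Q=\lambda+p^2+ph\ge\lambda\quad\text{on }(0,d] .
\]
So it maps $(0,d]$ diffeomorphically onto $[0,\infty)$. Its inverse $t(p)$ is also a smooth function of $1/p=y/y'$ up to $t=0$. On $[0,d]$ define
\[
w(t)=2f(t)\int_t^d\frac{(y')^2}{f},\qquad \alpha=w+yy',\qquad\beta(t)=\int_t^dw .
\]
Then $w\ge0$ and $\beta\ge0$. Since $\alpha(d)=\beta(d)=w(d)=0$, the pair $(\alpha,\beta)$ is admissible when regarded as a function of $p$. In this section, primes denote derivatives in $t$.

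\begin{lemma}\label{ode}
Let $z=wh-\alpha'$. Then
\[
\alpha-w=\frac pQ\,z,\qquad z-\alpha h=1+k^2\beta,\qquad\alpha(0)=\rho(\lambda,k).
\]
\end{lemma}

\begin{proof}
We have $w'=hw-2(y')^2$ and $(yy')'=(y')^2-hyy'-\lambda y^2$. Thus $z=(y')^2+hyy'+\lambda y^2=Qy^2$, which gives the first identity.

Next, $z-\alpha h=(y')^2+\lambda y^2-wh$. This equals $1$ at $t=d$, and its derivative is
\[
-2h(y')^2-h\big(hw-2(y')^2\big)-w(k^2-h^2)=-k^2w=k^2\beta'.
\]
This proves the second identity.

Finally, $\big(f(\alpha+\beta h)\big)'=f\,(-z+\alpha h+k^2\beta)=-f$. Integrating over $[0,d]$ and using $h(0)=0$, we get the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
We regard $t=t(|\nabla\varphi|/|\varphi|)$, and with it $h,Q,w,z,\alpha,\beta$, as functions on $M$. Put $\delta=H-h$ and $\sigma=p/Q\ge0$. By \eqref{eq:dp},
\[
\nabla t=-Q^{-1}\nabla p=(1+\sigma\delta)\,\nu-\sigma B .
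\]
For $X=\alpha\nu+\beta J$, using \eqref{eq:divJ} and $\beta'=-w$, we find
\begin{align*}
\dv X&=(\alpha'-wH)(1+\sigma\delta)+\alpha H-w\sigma|B|^2-\beta K\\
&=(\alpha h-z)+(\alpha-w-\sigma z)\,\delta-w\sigma\,(\delta^2+|B|^2)-\beta K .
\end{align*}
By Lemma \ref{ode}, this becomes
\[
\dv X=-1-w\sigma\,(\delta^2+|B|^2)-\beta\,(K+k^2)\ \le\ -1 .
\]
The value $p=\infty$ corresponds to $t=0$. So \eqref{eq:fluxM} gives $|M|\le2\rho(\lambda,k)\,|N|$.

It remains to prove optimality. For $a>0$ let $f_a(t)=\cosh\big(k\operatorname{dist}(t,2a\ZZ)\big)$. Its corners, at the odd multiples of $a$, are concave. Hence $f_a''\le k^2f_a$ in the sense of distributions. The same inequality holds for the convolution $f_{a,\varepsilon}$ of $f_a$ with an even nonnegative mollifier of width $\varepsilon$. So the torus $(\RR/4a\ZZ)\times\mathbb S^1$, with the metric $dt^2+f_{a,\varepsilon}(t)^2d\theta^2$, has $K=-f_{a,\varepsilon}''/f_{a,\varepsilon}\ge-k^2$.

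Let $\mu(a,\varepsilon)$ be the first eigenvalue of the problem
\[
-(f_{a,\varepsilon}u')'=\mu f_{a,\varepsilon}u\quad\text{on }(0,a),\qquad u(0)=u'(a)=0 .
\]
We extend its eigenfunction evenly about $a$ and oddly about $0$. The result is an eigenfunction on the torus with nodal set $\{t=0\}\cup\{t=2a\}$, so that
\[
\frac{|N|}{|M|}=\frac{f_{a,\varepsilon}(0)}{2\int_0^af_{a,\varepsilon}} .
\]
The function $\mu$ is continuous up to $\varepsilon=0$, and $\mu(d,0)=\lambda$. Moreover, $\mu(a,0)$ is strictly decreasing in $a$, as one sees by extending a minimizer of the Rayleigh quotient by a constant. So for small $\varepsilon$ there is $a_\varepsilon$ with $\mu(a_\varepsilon,\varepsilon)=\lambda$ and $a_\varepsilon\to d$. For these tori, $|N|/|M|\to1/(2\rho(\lambda,k))$.
\end{proof}

\section{The local estimate}\label{loc}

The flux of $X$ through an arbitrary curve involves second derivatives of $\varphi$, which we do not control. We avoid this by working with the ground states of the pieces into which $N$ cuts the disc.

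\begin{proof}[Proof of Theorem \ref{local}]
Consider the discs $\{x\in D:\operatorname{dist}(x,\pa D)\ge\varepsilon\}$. By Sard's theorem, for almost every small $\varepsilon$ the boundary of this disc avoids the singular points and is transversal to $N$. It suffices to prove the inequality for these discs and let $\varepsilon\to0$. So we may assume that $\varphi$ is a solution near $D$, and that $\pa D$ has these two properties.

Then $G=(N\cap D)\cup\pa D$ is a finite graph. Let $\Omega$ be a component of $D\setminus G$, and let $\mu$ be its first Dirichlet eigenvalue. The corners of $\Omega$ have angles in $(0,\pi)$. Rounding them off, we exhaust $\Omega$ by smooth domains with the same Euler characteristic, whose areas, perimeters and first eigenvalues converge to those of $\Omega$. Applying Proposition \ref{domain} to these domains and passing to the limit, we get
\begin{equation}\label{eq:piece}
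|\Omega|\le\frac{\pi\,|\pa\Omega|}{2\sqrt\mu}+\frac\gamma\mu\Big(\int_\Omega K^+-2\pi\chi(\Omega)\Big).
\end{equation}

If $\overline\Omega$ does not meet $\pa D$, then $\mu=\lambda$. Otherwise we call $\Omega$ a boundary piece. In that case $\mu\ge\lambda$, because $|\varphi|$ is a positive solution in $\Omega$. Also $\chi(\Omega)\le1$, because $\Omega$ is a subdomain of a disc. In \eqref{eq:piece} we may therefore replace $-\chi(\Omega)$ by the nonnegative number $1-\chi(\Omega)$, and then replace $\mu$ by $\lambda$. If $b$ is the number of boundary pieces, summation gives
\[
\lambda|D|\le\frac\pi2\sqrt\lambda\,\big(2|N|+|\pa D|\big)+\gamma\int_DK^+-2\pi\gamma\Big(\sum_\Omega\chi(\Omega)-b\Big).
\]

It remains to show that $\sum_\Omega\chi(\Omega)\ge b$. Let $G_0$ be the component of $G$ that contains $\pa D$. No vertex of $G$ has degree less than two, so every component of $G$ has nonpositive Euler characteristic. Hence
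\[
\sum_\Omega\chi(\Omega)=1-\chi(G)\ge1-\chi(G_0).
\]
The right hand side is the number of components of $D\setminus G_0$, each of which is an open disc. The rest of $G$ meets each of these discs in a compact set. The complement of a compact set in an open disc has only one component that is not relatively compact. So each of these discs contains at most one boundary piece, and $1-\chi(G_0)\ge b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sturm}]
Fix $\varepsilon>0$, and let $D\subset\{V>0\}$ be a compact smooth disc on which $\max V\le(1+\varepsilon)^2\min V$. In the metric $Vg$, the function $u_\hbar$ solves $-\Delta u_\hbar=\hbar^{-2}u_\hbar$ in $D$. By unique continuation it does not vanish identically there.

We apply Theorem \ref{local} in this metric. The perimeter and curvature terms do not depend on $\hbar$. Returning to $g$, we get
\[
\liminf_{\hbar\to0}\ \hbar\,|\{u_\hbar=0\}\cap D|\ \ge\ \frac1{\pi\sqrt{\max_DV}}\int_DV\ \ge\ \frac1{\pi(1+\varepsilon)}\int_D\sqrt V .
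\]
By Vitali's covering theorem, disjoint discs of this kind cover almost all of $\{V>0\}$. We sum over finite subfamilies, and then let $\varepsilon\to0$.
\end{proof}

\begin{remark}
Corollary \ref{sturm} with $V=1$ applies to Dirichlet, Neumann or Robin eigenfunctions of any planar domain, whatever the regularity of its boundary. It gives the constant $1/\pi$ in place of the constant $1/(2j_0)$ of \cite{BG}. The eigenfunctions $\sin(jx_1)\sin x_2$ of the square $(0,\pi)^2$ show that it cannot be improved.
\end{remark}

\end{document}
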